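\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\G{\mathbb{G}}
\def\TV{\mathrm{TV}}
\def\opt{\mathrm{opt}}
\def\negl{\mathrm{negl}}
\def\bu{\mathbf{u}}
\def\bv{\mathbf{v}}
\def\bw{\mathbf{w}}
\def\be{\mathbf{e}}

\begin{document}
\title{Polynomial-Time Learning of Gaussian Mixtures and Other Explicit Models under Differential Privacy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mixtures of a fixed number of arbitrary Gaussians can be learned in polynomial time, and they can be learned under differential privacy from polynomially many observations. We show that the two requirements can be met together, with no condition on separation, mixing weights or parameter ranges, and even when the model is misspecified. The result follows from a general reduction that privatizes any polynomial-time distribution learner whose hypotheses can always be sampled and have their densities evaluated within a polynomial factor. The reduction draws candidate points from blockwise estimates and screens each candidate by a private stability test and a Huber aggregate of its log-likelihoods. We also show that polynomial-time learnability alone is insufficient. Under a standard cryptographic assumption, we exhibit a class that is efficiently learnable with both a sampler and a density evaluator, while no efficient private algorithm can produce either.
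\end{abstract}

\noindent{\sl Keywords and phrases:} Computational complexity; density estimation; differential privacy; Gaussian mixture; Huber aggregation.

\section{Introduction}

Fitting a probability distribution is the first step in clustering, simulation and the release of synthetic data. When the observations describe individuals, the fitted distribution should satisfy differential privacy (DP). The statistical feasibility of this task is now understood in great generality: \citet{afzali2026} proved that every learnable class of distributions is privately learnable.

Much less is known about running time, and Gaussian mixtures are the central example. For each fixed $k$, an arbitrary mixture of $k$ Gaussians in $\R^d$ can be learned in total variation in polynomial time \citep{moitra2010,bakshi2022}. To our knowledge, every private algorithm for this problem either restricts the mixture or fails to run in polynomial time. The difficulty is that two accurate fits may have very different parameters. A light component can be placed anywhere, and overlapping components can trade mass. Hence the parameters fitted on different parts of the data cannot simply be averaged.

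We give a polynomial-time private algorithm for arbitrary mixtures. More generally, we answer the question of whether efficient distribution learning implies efficient private distribution learning. It does whenever every hypothesis comes with a sampler and a matching approximate density. Without that guarantee, the implication is false under a standard cryptographic assumption.

\subsection{Related literature}

Three lines of research are relevant to this paper.

\medskip\noindent\textbf{Private distribution learning.}
Early efficient algorithms for private Gaussian mixtures require well-separated components \citep{nissim2007,kamath2019,tsfadia2022}. The closest algorithmic result is that of \citet{arbas2023}, who privatized parameter learning. Their cost grows with the reciprocals of the smallest weight and of the smallest distance between components. Without such conditions, sample bounds were obtained by \citet{adenali2021} for axis-aligned mixtures, and by \citet{afzali2024,afzali2025} and \citet{ashtiani2024} for general mixtures, through procedures that are not efficient. For general classes, \citet{bun2024} separated private from non-private learning at a fixed accuracy, while \citet{afzali2026} established the general implication quoted above. The statistical implication is thus due to them, and our claims concern computation.

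\medskip\noindent\textbf{Private aggregation of blockwise estimates.}
Our starting point is the mechanism that \citet{cen2026} designed for loading spaces in tensor factor models. They privately test whether most pairs of blockwise estimates agree, and prove that agreement makes the Huber aggregate insensitive to any single block. Their construction draws on subsample-and-aggregate \citep{nissim2007}, propose-test-release \citep{dworklei2009}, agreement scores \citep{tsfadia2022} and private Huber estimation \citep{zhao2024}; see also \citet{ashtiani2022}. Training a new model on privatized outputs of blockwise models is the teacher--student scheme of \citet{papernot2017} and \citet{bassily2018}. Private sampling was formalized by \citet{raskhodnikova2021}, and \citet{cohen2023} aggregated generative teachers by coordinated sampling. \citet{vyas2023} rejected samples according to likelihood ratios between models trained on shards, with the aim of copyright protection rather than DP.

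\medskip\noindent\textbf{Computational cost of privacy.}
Cryptographic hardness is known for private query release and synthetic data \citep{dwork2009,ullman2011}, and for private classification \citep{bun2016}. We work instead in the distribution learning model of \citet{kearns1994}, where a separation must also supply an efficient non-private learner for the entire distribution. Our lower bound adapts the hybrid argument behind the risky traitor tracing of \citet{goyal2018}, and uses dual bases in bilinear groups as in \citet{chen2012}.

\subsection{List of contributions}

Firstly, we construct a polynomial-time reduction from private to non-private distribution learning (Theorems~\ref{thm:sample} and~\ref{thm:learn}). The new step is to apply the test and the Huber aggregate to the log-likelihoods of one candidate point. These are scalars, and accurate estimates agree on them at most points regardless of parametrization. The reduction preserves properness and agnostic guarantees, the latter with a larger constant. It tolerates polynomial multiplicative errors in the densities, and on $\{0,1\}^d$ it yields pure DP.

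Secondly, we obtain what is, to our knowledge, the first polynomial-time private algorithm for learning mixtures of a fixed number of arbitrary Gaussians (Theorem~\ref{thm:gmm}). It returns a mixture with the same number of components and is robust to contamination in total variation.

Thirdly, we prove that, under the symmetric external Diffie--Hellman assumption, some efficiently learnable class has no efficient private learner (Theorem~\ref{thm:lower}). A single class gives the separation both for learning with a sampler and for learning with an evaluator.

\subsection{Notation and organization}

We write $[n]=\{1,\ldots,n\}$, use $\TV$ for total variation distance, and identify a density with its distribution. The Laplace distribution with scale $s$ is $\mathrm{Lap}(s)$, and $\bot$ denotes a failure output. The notation $\negl$ stands for a quantity that decays faster than any inverse polynomial in the security parameter.

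Section~\ref{sec:method} describes the mechanism and its privacy guarantee. Section~\ref{sec:theory} gives the general upper and lower bounds, Section~\ref{sec:gmm} treats Gaussian mixtures, and Section~\ref{sec:disc} lists the remaining questions. All proofs are in the appendix.

\section{Methodology}\label{sec:method}

We specify the learning model in Section~\ref{sub:model}, turn blockwise estimates into a private synthetic sample in Section~\ref{sub:alg}, and analyze privacy in Section~\ref{sub:priv}.

\subsection{Learning model and differential privacy}\label{sub:model}

Records take values in a measurable space $\mathcal Z$ with a $\sigma$-finite measure $\nu$. Datasets in $\mathcal Z^n$ are called neighbors when they agree in all but at most one position.

\begin{definition}[Differential privacy]
A mechanism $\mathcal M$ is $(\varepsilon,\delta)$-DP if
\[
\P\{\mathcal M(\mathcal D)\in S\}\le e^\varepsilon\,\P\{\mathcal M(\mathcal D')\in S\}+\delta
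\]
for all neighbors $\mathcal D,\mathcal D'$ and all measurable $S$. The case $\delta=0$ is called pure DP.
\end{definition}

Let $\mathcal H$ be a set of hypotheses, each describing a probability density with respect to $\nu$. A \emph{learner} is a randomized algorithm $L$ that maps every dataset in $\mathcal Z^m$ to an element of $\mathcal H$. A class $\mathcal C$ is \emph{efficiently learnable by $\mathcal H$} if there are learners $L_\alpha$, using $m(\alpha)$ records, such that
\begin{equation}\label{eq:learn}
\E\,\TV\{L_\alpha(X_1,\ldots,X_{m(\alpha)}),P\}\le\alpha
\quad\text{for i.i.d.\ records from any }P\in\mathcal C,
\end{equation}
with sample size and running time polynomial in $1/\alpha$ and the size of the problem. Appendix~\ref{app:model} describes the computational model.

\begin{assumption}[Explicit hypotheses]\label{ass:explicit}
There are a known $K\ge1$ and two polynomial-time procedures with the following properties for every $h\in\mathcal H$. The sampler draws a point from $h$. The evaluator maps each $x\in\mathcal Z$ to a value $\ell_h(x)\in[-\infty,\infty)$ such that
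\[
K^{-1}h(x)\le \exp\{\ell_h(x)\}\le K h(x).
\]
\end{assumption}

The assumption holds with $K=1$ for Gaussian mixtures, mixtures of product distributions, Bayesian networks given by probability tables, and hidden Markov models. Allowing $K>1$ accommodates approximate normalizing constants and numerical integration.

\subsection{Private sampling from blockwise estimates}\label{sub:alg}

Suppose that $N$ synthetic records are required, and let $\varepsilon,\delta\in(0,1]$. We set
\begin{equation}\label{eq:par}
\begin{gathered}
T:=8N+\lceil32\log(2/\delta)\rceil,\qquad
\varepsilon_0:=\frac{\varepsilon}{2\sqrt{2T\log(2/\delta)}},\qquad
\delta_0:=\frac{\delta}{2T},\\
r:=2\log(2K),\qquad
B:=\Big\lceil\varepsilon_0^{-1}\max\big\{(2K)^{14},\,256\log(1/\delta_0)\big\}\Big\rceil .
\end{gathered}
\end{equation}
For fixed $K$, the number of blocks $B$ is of order $\sqrt N/\varepsilon$ up to logarithmic factors. We have not optimized the constants.

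For a list $y_1,\ldots,y_B\in[-\infty,\infty)$, define the agreement score and the Huber estimating function by
\begin{equation}\label{eq:score}
q:=\frac1B\big|\{(b,c)\in[B]^2: y_b,y_c\in\R,\ |y_b-y_c|\le r\}\big|,
\qquad
\Psi(u):=\sum_{b=1}^B\psi(y_b-u).
\end{equation}
Here $\psi(t):=\max\{-4r,\min(t,4r)\}$ is the derivative of the Huber loss with radius $4r$, and $\psi(-\infty)=-4r$. The Huber aggregate is the root of $\Psi$. By Lemma~\ref{lem:huber} below, it exists and is unique whenever Algorithm~\ref{alg} uses it.

\begin{algorithm}[ht]
\caption{Private synthetic sample}\label{alg}
\begin{algorithmic}
\STATE \textbf{Input:} A dataset of $Bm$ records; a learner $L$ using $m$ records; $N$, $K$, $\varepsilon$ and $\delta$.
\STATE Split the records into $B$ consecutive blocks. Run $L$ independently on each to obtain $h_1,\ldots,h_B$.
\FOR{$t=1$ to $T$}
\STATE Draw $J$ uniformly from $[B]$, a candidate $x\sim h_J$, and $W\sim\mathrm{Lap}(4/\varepsilon_0)$.
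\STATE Compute the score $q(x)$ of the list $\ell_{h_1}(x),\ldots,\ell_{h_B}(x)$.
\IF{$q(x)<7B/8$ or $q(x)+W<29B/32$}
\STATE Set $Z_t:=\bot$.
\ELSE
\STATE Compute the Huber aggregate $H(x)$ of the same list, and let
\[
w_b(x):=\min\big[1,\ \exp\{H(x)+2r-\ell_{h_b}(x)\}\big],\qquad b\in[B].
\]
\STATE Set $Z_t:=x$ with probability $w_J(x)/2$, and $Z_t:=\bot$ otherwise.
\ENDIF
\ENDFOR
\STATE \textbf{Output:} The first $N$ values $Z_t$ that differ from $\bot$, or $\bot$ if there are fewer than $N$.
\end{algorithmic}
\end{algorithm}

The test discards candidates whose likelihood is disputed among the blocks. The weight $w_J$ deals with a different danger, namely a candidate that most blocks consider very unlikely but its own block favors. It caps the contribution of each block to the output density at a multiple of the consensus level $e^{H(x)}$. Accepted candidates are released without perturbation, so the mechanism needs no metric or scale on $\mathcal Z$.

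\subsection{Sensitivity analysis and privacy guarantees}\label{sub:priv}

The following lemma is a scalar version of Lemma~1 of \citet{cen2026}, with different constants and with entries allowed to equal $-\infty$.

\begin{lemma}\label{lem:huber}
Let $B\ge8$, and let $(y_b)$ and $(y'_b)$ be lists that agree outside one index $i$. Their scores satisfy $|q-q'|\le2$. If $q\ge7B/8$, then both lists have unique Huber aggregates $H$ and $H'$, and
\[
|H-H'|\le\frac{32r}{3B}.
\]
In that case, at least $3B/4$ indices $c\ne i$ satisfy $|y_c-H|\le4r$.
\end{lemma}

In Algorithm~\ref{alg}, an additive change in $H(x)$ becomes a multiplicative change in the weights. The last assertion of the lemma shows that a single block supplies only a small fraction of the output density at any point that passes the test. Together these facts bound the likelihood ratio between neighbors.

\begin{proposition}\label{prop:dp}
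Under Assumption~\ref{ass:explicit}, Algorithm~\ref{alg} is $(\varepsilon,\delta)$-DP for every learner $L$. It makes $B$ calls to $L$, $T$ calls to the sampler and $TB$ calls to the evaluator, and performs $O(TB^2)$ further operations.
\end{proposition}

Neither the accuracy of $L$ nor a model for the records is used in Proposition~\ref{prop:dp}.

\section{Main theoretical results}\label{sec:theory}

Section~\ref{sub:upper} shows that the synthetic sample can replace real data in a second run of the learner. Section~\ref{sub:lower} shows that Assumption~\ref{ass:explicit} cannot be dropped.

\subsection{Non-asymptotic upper bound}\label{sub:upper}

\begin{theorem}\label{thm:sample}
Let Assumption~\ref{ass:explicit} hold, let the records be i.i.d.\ from an arbitrary distribution $P$, and suppose that $\E\,\TV(h_1,P)\le\eta$. There is a distribution $Q$, determined by $h_1,\ldots,h_B$, such that
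\[
\E\,\TV(Q,P)\le261\eta+\delta/N .
\]
Moreover, there are $Y_1,\ldots,Y_N$, i.i.d.\ from $Q$ conditionally on $h_1,\ldots,h_B$, such that Algorithm~\ref{alg} outputs $(Y_1,\ldots,Y_N)$ with probability at least $1-520\eta-\delta$. In particular, the law of the output is within total variation distance $781N\eta+2\delta$ of $P^{\otimes N}$.
\end{theorem}

By the last assertion, any procedure that needs $N$ observations can be run privately on the synthetic sample, once $\eta$ is small relative to $1/N$. For distribution learning, we apply a learner to the output of Algorithm~\ref{alg}, and return a fixed element of $\mathcal H$ if that output is $\bot$. Write $\opt(P):=\inf_{P_0\in\mathcal C}\TV(P,P_0)$.

\begin{theorem}\label{thm:learn}
Let Assumption~\ref{ass:explicit} hold, and let $\alpha,\varepsilon\in(0,1]$ and $0<\delta\le\alpha/8$.
\begin{enumerate}
\item[(i)] Suppose that \eqref{eq:learn} holds at every accuracy level, and put $N=m(\alpha/2)$. There is an $(\varepsilon,\delta)$-DP learner that uses $B\cdot m\{\alpha/(3200N)\}$ records and returns $\widehat h\in\mathcal H$ with $\E\,\TV(\widehat h,P)\le\alpha$ for every $P\in\mathcal C$.
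\item[(ii)] Suppose that a learner using $m$ records has expected error at most $A\,\opt(P)+\alpha$ for every distribution $P$, where $A\ge1$, and put $N=m$. There is an $(\varepsilon,\delta)$-DP learner that uses $Bm$ records and returns $\widehat h\in\mathcal H$ with
\[
\E\,\TV(\widehat h,P)\le1100A\{A\,\opt(P)+\alpha\}\quad\text{for every }P.
\]
\end{enumerate}
In both cases, $B$ is given by \eqref{eq:par}, and the cost is that of Algorithm~\ref{alg} plus one call to a non-private learner.
\end{theorem}

The restriction on $\delta$ can always be met by decreasing it. Consequently, when $K$ is polynomially bounded, a class that is efficiently learnable by $\mathcal H$ is privately learnable by $\mathcal H$ in time polynomial in the problem size, $1/\alpha$, $1/\varepsilon$ and $\log(1/\delta)$. For fixed $K$, the sample size in part~(ii) is $m^{3/2}/\varepsilon$ up to logarithmic factors. Since $\delta$ may be exponentially small, a standard mixing argument removes it on discrete domains.

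\begin{corollary}\label{cor:pure}
Let $\mathcal Z=\{0,1\}^d$, and let Assumption~\ref{ass:explicit} hold with polynomially bounded $K$. Every class that is efficiently learnable by $\mathcal H$ is also efficiently learnable by $\mathcal H$ under pure $\varepsilon$-DP, with cost polynomial in $1/\varepsilon$.
\end{corollary}

For instance, the corollary applies to the polynomial-time learner of \citet{feldman2008} for mixtures of a fixed number of product distributions.

\subsection{Computational lower bound}\label{sub:lower}

For a security parameter $\lambda$, let $\G_1,\G_2,\G_T$ be public cyclic groups of prime order $p\ge2^\lambda$, with generators $g_1,g_2$ for the first two. Their elements have unique, recognizable encodings of polynomial length. The group operations and a nondegenerate bilinear map $\G_1\times\G_2\to\G_T$ are computable in polynomial time. For a scalar or vector $\bv$ over $\F_p$, write $[\bv]_a$ for $g_a$ raised to the entries of $\bv$. The bilinear map lets anyone test whether $\langle\bv,\bw\rangle=0$ from $[\bv]_1$ and $[\bw]_2$.

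\begin{assumption}[Symmetric external Diffie--Hellman]\label{ass:sxdh}
For $a\in\{1,2\}$ and independent uniform $x,y,z\in\F_p$, no polynomial-time algorithm distinguishes $[(z,x,xz)]_a$ from $[(z,x,y)]_a$ with non-negligible advantage.
\end{assumption}

Let $\mathcal Z$ be the disjoint union of $\G_1^4$ and $\G_2^4$. The class $\mathcal C_\lambda$ consists of the distributions
\[
P_{\bu}:=\tfrac12\,\mathrm{Unif}\{[\bv]_1:\bv\in\mathrm{span}(\bu)\}
+\tfrac12\,\mathrm{Unif}\{[\bw]_2:\langle\bu,\bw\rangle=0\},
\qquad\bu\in\F_p^4\setminus\{0\}.
\]
Call a sampling circuit \emph{accurate} for $P$ if its output law is within total variation distance $1/16$ of $P$. Call an evaluation circuit $E$ \emph{accurate} for $P$ if $\frac12\sum_{z}|E(z)-P(z)|\le1/16$.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(i)] Given $O\{\log(2/\beta)\}$ records from any $P\in\mathcal C_\lambda$, a polynomial-time algorithm returns a sampler and an evaluator that are both exact for $P$, with probability at least $1-\beta$.
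\item[(ii)] Let Assumption~\ref{ass:sxdh} hold, fix $\varepsilon>0$, and let $n$ be a polynomial in $\lambda$. Consider any polynomial-time $(\varepsilon,1/(6n))$-DP algorithm on $n$ records that returns a sampling circuit or an evaluation circuit. For all large $\lambda$, there is $P\in\mathcal C_\lambda$ for which its output is accurate with probability less than $9/10$.
\end{enumerate}
\end{theorem}

The obstruction is purely computational. Since $|\mathcal C_\lambda|\le p^4$, private hypothesis selection learns the class to constant accuracy from $O(\log p)$ records \citep{bun2019}. The order of $\delta$ in part~(ii) is sharp, because running the learner of part~(i) on a random subset of constant size is $(0,O(1/n))$-DP.

The learner in part~(i) violates Assumption~\ref{ass:explicit} only on atypical datasets. If the records span subspaces that are too small, its sampler and evaluator disagree, and the group encoding conceals this. Thus the two procedures must be required to match for \emph{every} hypothesis. Some hardness assumption is also unavoidable for samplers. If $\mathrm P=\mathrm{NP}$, approximate counting \citep{stockmeyer1983} equips every sampling circuit with an evaluator with $K=2$, and Theorem~\ref{thm:learn} applies.

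\section{Gaussian mixtures}\label{sec:gmm}

Let $\mathcal G_{k,d}$ be the class of all mixtures of at most $k$ Gaussians on $\R^d$ with positive definite covariance matrices. We use the following form of the main result of \citet{bakshi2022}. For each fixed $k$, there are $C_k,c_k>0$ and an algorithm whose sample size and running time are polynomial in $d$ and $1/\omega$. Given i.i.d.\ records from a distribution within total variation distance $\omega$ of some $P_0\in\mathcal G_{k,d}$, it returns a $k$-component Gaussian mixture within $C_k\omega^{c_k}$ of $P_0$ with probability at least $9/10$.

\begin{theorem}\label{thm:gmm}
For each fixed $k$, there are $C,c>0$ and an algorithm with the following properties for all $d\ge1$ and $\omega,\varepsilon,\delta\in(0,1)$. It is $(\varepsilon,\delta)$-DP, uses
\[
n=\mathrm{poly}(d,1/\omega)\cdot\frac{\log^2(2/\delta)}{\varepsilon}
\]
records, and runs in time polynomial in $n$ and $d$. If the records are i.i.d.\ from a distribution $P$ with $\TV(P,P_0)\le\omega$ for some $P_0\in\mathcal G_{k,d}$, then its output $\widehat h\in\mathcal G_{k,d}$ satisfies
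\[
\E\,\TV(\widehat h,P_0)\le C\omega^{c}.
\]
In particular, $\mathcal G_{k,d}$ is privately learnable to error $\alpha$ in time $\mathrm{poly}\{d,1/\alpha,1/\varepsilon,\log(1/\delta)\}$.
\end{theorem}

In contrast with \citet{arbas2023}, the bound does not involve the mixing weights or the distances between components. It is also free of the sizes of the means and the condition numbers of the covariances. The degree of the polynomial depends on $k$ only through the non-private algorithm.

\section{Discussion}\label{sec:disc}

We have shown that efficient distribution learners with explicit hypotheses can be made private in polynomial time, which settles the case of arbitrary Gaussian mixtures with a fixed number of components. Under Assumption~\ref{ass:sxdh}, the same statement fails for unrestricted learners.

Two quantitative questions remain. Firstly, we do not claim that our sample sizes are optimal. For Gaussian mixtures they are much larger than those of the inefficient procedure of \citet{ashtiani2024}, partly because of the non-private algorithm and partly because of the reduction. Secondly, Theorem~\ref{thm:learn}(ii) turns an approximation factor $A$ into $O(A^2)$, since the learner is applied twice. It would be useful to know whether an efficient reduction can retain a factor close to $A$.

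\appendix

\section{Additional details and discussion}\label{app:model}

For the upper bounds, we count operations on real numbers and exact draws from uniform, Laplace and Gaussian distributions. Suppose that a finite-precision implementation is within total variation distance $\xi$ of the ideal mechanism on every dataset. The definition of DP then shows that it is $(\varepsilon,\delta+(1+e^\varepsilon)\xi)$-DP. Multiplicative errors of the evaluator do not count toward $\xi$, since they are covered by $K$. The lower bound concerns ordinary probabilistic polynomial time, with access to uniform elements of $\F_p$.

A non-private algorithm may misbehave on atypical data. We stop it at its time bound and replace any output outside $\mathcal H$ by a fixed hypothesis. For Gaussian mixtures, this only requires checking the weights and the positive definiteness of the covariances.

\section{Proofs for the main results}

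\subsection{Proofs on privacy guarantee}

\begin{proof}[Proof of Lemma~\ref{lem:huber}]
Only $2B-1$ ordered pairs involve $i$, so $|q-q'|\le2$.

Suppose that $q\ge7B/8$. By averaging, some finite entry $y$ of the first list has at least $7B/8$ entries within distance $r$. Removing the index $i$ leaves a set $\mathcal I$ with $|\mathcal I|\ge7B/8-1\ge3B/4$, such that $y_c=y_c'\in[y-r,y+r]$ for $c\in\mathcal I$.

At $u=y+3r$, each term of $\Psi(u)$ indexed by $\mathcal I$ is at most $-2r$, and every other term is at most $4r$. Hence
\[
\Psi(y+3r)\le-\frac{3B}{4}\cdot2r+\frac B4\cdot4r<0,
\]
and likewise $\Psi(y-3r)>0$. All terms of $\Psi$ are continuous and nonincreasing, and those indexed by $\mathcal I$ have slope $-1$ on $[y-3r,y+3r]$. Therefore $\Psi$ has a unique root $H$, which lies in this interval. In particular, $|y_c-H|\le4r$ for $c\in\mathcal I$.

The same reasoning applies to the function $\Psi'$ of the second list and its root $H'$. As $|\Psi-\Psi'|\le8r$ everywhere,
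\[
\frac{3B}{4}|H-H'|\le|\Psi(H')-\Psi(H)|=|\Psi(H')-\Psi'(H')|\le8r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dp}]
Fix two neighboring datasets and the random coins of all runs of $L$. The resulting lists of hypotheses agree outside one index $i$. Primes refer to the second dataset.

\medskip\noindent\textbf{Step 1. Density of one trial.}
Let $\overline h:=B^{-1}\sum_bh_b$. Define $\pi(x):=\P\{q(x)+W\ge29B/32\}$ when $q(x)\ge7B/8$, and $\pi(x):=0$ otherwise. Where the weights are not computed, set $w_b(x):=1$. On $\mathcal Z$, the outcome $Z_t$ has density
\begin{equation}\label{eq:g}
g(x)=\frac{\pi(x)}{2B}\sum_{b=1}^Bh_b(x)w_b(x)\le\frac{\pi(x)\overline h(x)}2 .
\end{equation}

\medskip\noindent\textbf{Step 2. Pointwise comparison.}
We show that, for every $x$,
\begin{equation}\label{eq:pointwise}
g(x)\le e^{\varepsilon_0}g'(x)+\delta_0\overline h(x)/2 .
\end{equation}
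We suppress the argument $x$. If $\min(q,q')<7B/8$, then $q<7B/8+2$. By \eqref{eq:par}, we have $B\ge128$ and
\[
\pi\le\P(W\ge B/32-2)\le\P(W\ge B/64)\le e^{-\varepsilon_0B/256}\le\delta_0 .
\]
In this case \eqref{eq:pointwise} follows from \eqref{eq:g}.

Now let $\min(q,q')\ge7B/8$. Since $|q-q'|\le2$, the form of the Laplace density gives $\pi\le e^{\varepsilon_0/2}\pi'$. Lemma~\ref{lem:huber} gives $w_b\le e^{32r/(3B)}w'_b$ for $b\ne i$. By Assumption~\ref{ass:explicit},
\[
h_iw_i\le Ke^{H+2r},
\qquad
h_cw_c\ge K^{-1}\min\{e^{\ell_{h_c}},e^{H+2r}\}\ge K^{-1}e^{H-4r},
\]
where the last inequality holds for at least $3B/4$ indices $c\ne i$ by Lemma~\ref{lem:huber}. Since $e^{6r}=(2K)^{12}$, it follows that
\[
h_iw_i\le\frac{4K^2e^{6r}}{3B}\sum_{c\ne i}h_cw_c=\frac{(2K)^{14}}{3B}\sum_{c\ne i}h_cw_c .
\]
Combining these bounds with $h_i'w_i'\ge0$, we obtain
\[
g\le\exp\Big\{\frac{\varepsilon_0}2+\frac{(2K)^{14}}{3B}+\frac{32r}{3B}\Big\}g'\le e^{\varepsilon_0}g',
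\]
because $32r\le(2K)^{14}/2$ and $B\ge(2K)^{14}/\varepsilon_0$. This proves \eqref{eq:pointwise}.

\medskip\noindent\textbf{Step 3. The failure outcome and composition.}
Let $s:=\int g\,d\nu$ and $s':=\int g'\,d\nu$, both at most $1/2$. Integrating \eqref{eq:pointwise} with the datasets exchanged gives $s\ge e^{-\varepsilon_0}s'-\delta_0/2$. As $s'\le1-s'$,
\[
1-s\le(2-e^{-\varepsilon_0})(1-s')+\delta_0/2\le e^{\varepsilon_0}(1-s')+\delta_0/2 .
\]
Together with \eqref{eq:pointwise}, this shows that each trial is $(\varepsilon_0,\delta_0)$-DP. By advanced composition \citep[Theorem~3.20]{dworkroth2014}, the $T$ trials are jointly DP with parameters
\[
\varepsilon_0\sqrt{2T\log(2/\delta)}+T\varepsilon_0(e^{\varepsilon_0}-1)
\le\frac\varepsilon2+\frac{\varepsilon^2}{4\log(2/\delta)}\le\varepsilon
\quad\text{and}\quad T\delta_0+\frac\delta2=\delta .
\]
The output is a function of the trials, and averaging over the coins of $L$ preserves the guarantee. Finally, both the score and the root of the piecewise linear function $\Psi$ can be computed in $O(B^2)$ operations.
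\end{proof}

\subsection{Auxiliary lemmas with proofs}

The first lemma bounds the mass removed by the test and the weights. The second is a standard consequence of Assumption~\ref{ass:sxdh}; compare \citet{chen2012}.

\begin{lemma}[Discarded mass]\label{lem:mass}
Fix $h_1,\ldots,h_B\in\mathcal H$ and a distribution $P$, and let $\overline\eta:=B^{-1}\sum_b\TV(h_b,P)$. The density in \eqref{eq:g} satisfies
\[
\zeta:=1-2\int g\,d\nu\le260\overline\eta+\delta_0 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mass}]
Let $f$ be the density of the absolutely continuous part of $P$, so that $\int|h_b-f|\,d\nu\le2\TV(h_b,P)$. Call block $b$ \emph{regular} at $x$ if $f(x)>0$ and $f(x)/2\le h_b(x)\le2f(x)$. Let $S_b$ be the set of points at which it is not regular. On $S_b$ we have $\max(h_b,f)\le2|h_b-f|$, and hence
\begin{equation}\label{eq:irregular}
\frac1B\sum_{b=1}^B\int_{S_b}\max(h_b,f)\,d\nu\le4\overline\eta .
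\end{equation}
Let $S$ consist of the points that belong to more than $B/32$ of the sets $S_b$. Markov's inequality and \eqref{eq:irregular} give $\int_Sf\,d\nu\le128\overline\eta$.

Fix $x\notin S$ and put $a:=\log f(x)-r/2$. The values $\ell_{h_b}(x)$ of the regular blocks lie in $[a,a+r]$. Thus $q(x)\ge(31/32)^2B\ge15B/16$, and
\[
1-\pi(x)\le\P(W<-B/32)\le\delta_0 .
\]
Moreover, $\Psi(a-r)\ge(31B/32)r-(B/32)4r>0$, so $H(x)>a-r$. Therefore $w_b(x)=1$ for every block that is regular at $x$.

For each $b$, split $\mathcal Z$ into $S_b$, $S\setminus S_b$ and the remainder. Using $h_b\le2f$ on the second part, we conclude that
\[
\zeta=\frac1B\sum_{b=1}^B\int h_b(1-\pi w_b)\,d\nu\le4\overline\eta+256\overline\eta+\delta_0 .\qedhere
\]
\end{proof}

\begin{lemma}[Hidden directions]\label{lem:hidden}
Let Assumption~\ref{ass:sxdh} hold. Let $(\bu_0,\ldots,\bu_3)$ be a uniformly random basis of $\F_p^4$ with dual basis $(\bu_0^*,\ldots,\bu_3^*)$, and fix distinct indices $a,b$. Suppose that a polynomial-time algorithm receives $[\bu_i]_1$ for all $i$ and $[\bu_i^*]_2$ for all $i\ne b$. Then it has negligible advantage in distinguishing polynomially many draws of $[x\bu_a]_1$ from equally many draws of $[x\bu_a+y\bu_b]_1$, where $x,y$ are uniform and fresh in each draw. The same holds when the two groups and the two bases are exchanged.
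\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:hidden}]
Consider $[z]_1$ together with polynomially many pairs $[(x,xz+y)]_1$. Changing one pair at a time, Assumption~\ref{ass:sxdh} shows that the case where every $y$ is zero is indistinguishable from the case where every $y$ is uniform.

Given such an input, draw a uniform basis $(\be_i)$ and compute its dual $(\be_i^*)$. Define $\bu_a:=\be_a+z\be_b$ and $\bu_i:=\be_i$ for $i\ne a$. This basis is uniform, and its dual is given by $\bu_b^*=\be_b^*-z\be_a^*$ and $\bu_i^*=\be_i^*$ for $i\ne b$. All the listed basis encodings can therefore be computed. So can
\[
[x\be_a+(xz+y)\be_b]_1=[x\bu_a+y\bu_b]_1 ,
\]
which proves the first assertion. The dual of a uniform basis is uniform, so the second follows by symmetry.
\end{proof}

\subsection{Proofs of theorems and corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Condition on $h_1,\ldots,h_B$. Let $Q:=g/\int g\,d\nu$, with $Q:=\overline h$ if the integral vanishes. Both $Q$ and $\overline h$ dominate $2g$, whose mass is $1-\zeta$. Hence $\TV(Q,\overline h)\le\zeta$. Convexity gives $\TV(\overline h,P)\le\overline\eta$, and Lemma~\ref{lem:mass} yields
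\[
\TV(Q,P)\le261\overline\eta+\delta_0 .
\]
The first assertion follows from $\E\overline\eta\le\eta$ and $\delta_0\le\delta/N$.

Continue the trials indefinitely, and let $Y_1,Y_2,\ldots$ be the accepted candidates. If $\zeta=1$, draw them from $Q$ instead. They are conditionally i.i.d.\ from $Q$, and the algorithm returns the first $N$ of them unless fewer than $N$ of its $T$ trials accept. When $\zeta\le1/2$, each trial accepts with probability at least $1/4$. Since $N\le T/8$, the Chernoff bound limits the conditional failure probability to $e^{-T/32}\le\delta/2$. Also,
\[
\P(\zeta>1/2)\le2\E\zeta\le520\eta+2\delta_0\le520\eta+\delta/2 .
\]
This proves the second assertion. The third follows from $\TV(Q^{\otimes N},P^{\otimes N})\le N\,\TV(Q,P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
In both parts, privacy follows from Proposition~\ref{prop:dp} by post-processing.

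For part~(i), run Algorithm~\ref{alg} with $L_\eta$, where $\eta=\alpha/(3200N)$, and apply $L_{\alpha/2}$ to its output. The loss takes values in $[0,1]$, so Theorem~\ref{thm:sample} gives
\[
\E\,\TV(\widehat h,P)\le\alpha/2+781N\eta+2\delta\le\alpha .
\]

For part~(ii), use the given learner $L$ in both stages, and put $\eta:=A\,\opt(P)+\alpha$. Apply its guarantee conditionally on the block estimates. Since $\opt(Q)\le\opt(P)+\TV(Q,P)$,
\[
\E\,\TV\{L(Y_1,\ldots,Y_N),Q\}\le\eta+A\,\E\,\TV(Q,P).
\]
By the triangle inequality, Theorem~\ref{thm:sample} and $\delta\le\eta$,
\[
\E\,\TV(\widehat h,P)\le\eta+(A+1)(261\eta+\delta)+520\eta+\delta\le1100A\eta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pure}]
We may assume $\varepsilon\le1$. In the construction for Theorem~\ref{thm:learn}(i), Algorithm~\ref{alg} has $M:=2^{dN}+1$ possible outputs. Run it with $\delta:=\varepsilon\alpha/(8M)$, so that $\log(1/\delta)$ is polynomially bounded. With probability $\alpha$, replace its output by a uniformly chosen one. If $\mu$ and $\mu'$ are the original output laws on neighbors, then for every output $z$,
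\[
(1-\alpha)\mu(z)+\frac\alpha M
\le e^\varepsilon(1-\alpha)\mu'(z)+\delta+\frac\alpha M
\le e^\varepsilon\Big\{(1-\alpha)\mu'(z)+\frac\alpha M\Big\}.
\]
The modified mechanism thus satisfies pure DP. The final expected error is at most $2\alpha$, and it remains to halve $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For part~(i), the sampler picks one of the two groups by a fair coin. It returns the product of the records in that group, each raised to an independent uniform power. The evaluator assigns $1/(2p)$ to $[\bv]_1$ if it is orthogonal to all records in $\G_2^4$, and $1/(2p^3)$ to $[\bw]_2$ if it is orthogonal to all records in $\G_1^4$. It assigns zero elsewhere. Both are exact once the exponents of the records span $\mathrm{span}(\bu)$ and $\bu^\perp$, respectively. Until then, each new record increases the sum of the two spanned dimensions with probability at least $1/4$. Four increases suffice, which proves part~(i).

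For part~(ii), suppose that for some large $\lambda$ the output is accurate with probability at least $9/10$ for every $P\in\mathcal C_\lambda$. We derive a contradiction in five steps.

\medskip\noindent\textbf{Step 1. The experiments.}
Convert the output into a polynomial-time randomized test $\Phi:\G_1^4\to\{0,1\}$. For an evaluator $E$, let $\Phi(z)=1$ exactly when $E(z)\ge1/(4p)$. For a sampler, make one fresh draw, and let $\Phi([\bv]_1)=1$ exactly when the draw has the form $[\bw]_2$ with $\langle\bv,\bw\rangle=0$.

Draw a basis and its dual as in Lemma~\ref{lem:hidden}. In every experiment below, record $i$ equals
\[
[x_i\bu_0]_1\qquad\text{or}\qquad[s_i\bu_1^*+t_i\bu_2^*+x_i\bu_3^*]_2,
\]
according to an independent fair coin, with $x_i$ independent and uniform. The experiments differ only in the law of $(s_i,t_i)_{i\in[n]}$, which is independent of the basis. Conditionally on the basis and the output of the algorithm, let $a_0$, $a_1$ and $a_2$ be the probabilities that $\Phi$ accepts
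\[
V_0:=[x\bu_0]_1,\qquad V_1:=[x\bu_0+y\bu_1]_1,\qquad V_2:=[x\bu_0+y\bu_2]_1,
\]
respectively, with fresh uniform $x,y$.

Neither the records nor $V_1$ require $[\bu_2]_1$. The exchanged form of Lemma~\ref{lem:hidden}, with $(a,b)=(3,2)$, therefore lets us add an independent uniform multiple of $\bu_2^*$ to each record in $\G_2^4$. Similarly, the records, $V_0$ and $V_2$ do not require $[\bu_1]_1$, so we may use $(a,b)=(3,1)$. This gives two facts:
\begin{enumerate}
\item[(a)] replacing all $t_i$ by independent uniform values changes $\E a_1$ by $\negl$;
\item[(b)] replacing all $s_i$ by independent uniform values changes $\E a_0$ and $\E a_2$ by $\negl$.
\end{enumerate}

\medskip\noindent\textbf{Step 2. Consequence of accuracy.}
For $0\le j\le n$, let $\E_j$ refer to the experiment in which $s_i=0$ for $i\le j$ and all other coefficients are independent and uniform. Put $F_j:=\E_ja_1$. When $j=0$, the records are i.i.d.\ from $P_{\bu_0}$ given the basis.

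For an accurate evaluator, $\Phi$ rejects at most $p/2$ points of the line spanned by $\bu_0$ and accepts at most $p/2$ points outside it. Indeed, each such point contributes at least $1/(4p)$ to an $\ell_1$ error of at most $1/8$. Since $V_1$ is uniform on $p^2$ points, $a_0\ge1/2$ and $a_1\le2/p$. An exact sampler has $a_0=1/2$ and $a_1\le1/p$, and an accurate one changes each quantity by at most $1/16$. In both cases, accuracy implies $a_0-a_1\ge3/8-2/p$. Hence
\[
\E_0a_0-F_0\ge\frac9{10}\Big(\frac38-\frac2p\Big)-\frac1{10}\ge\frac15 .
\]
When $j=n$, the records do not require $[\bu_1^*]_2$. Lemma~\ref{lem:hidden} with $(a,b)=(0,1)$ gives $|F_n-\E_na_0|\le\negl$, and fact~(b) gives $|\E_na_0-\E_0a_0|\le\negl$. Thus
\begin{equation}\label{eq:gap}
F_n-F_0\ge1/5-\negl .
\end{equation}

\medskip\noindent\textbf{Step 3. One distinguished record.}
Draw $J$ uniformly from $[n]$ and $\sigma_1,\ldots,\sigma_n$ independently and uniformly from $\F_p$. Let $\E_*$ refer to the experiment with
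\[
(s_i,t_i)=\begin{cases}(0,0),&i<J,\\ (\sigma_i,0),&i=J,\\ (\sigma_i,\sigma_i),&i>J.\end{cases}
\]
By fact~(a), $\E_*a_1$ is within $\negl$ of $n^{-1}\sum_{j=1}^nF_{j-1}$. By fact~(b) and the symmetry between $\bu_1$ and $\bu_2$, $\E_*a_2$ is within $\negl$ of $n^{-1}\sum_{j=1}^nF_j$. Writing $\Delta:=a_2-a_1$, we deduce from \eqref{eq:gap} that
\begin{equation}\label{eq:trace}
\E_*\Delta\ge\frac1{5n}-\negl .
\end{equation}

\medskip\noindent\textbf{Step 4. Replacing that record.}
Let $\E_\circ$ refer to the same experiment with $(s_J,t_J)=(0,0)$. The basis $(\bu_0,\bu_1,\bu_2-\bu_1,\bu_3)$ is uniform, and its dual is $(\bu_0^*,\bu_1^*+\bu_2^*,\bu_2^*,\bu_3^*)$. Since now $s_i=t_i$ for every $i$, the records can be generated without the third vector of this dual basis.

Let $D:=\Phi(V_2')-\Phi(V_1')$, where $V_1',V_2'$ are fresh copies of $V_1,V_2$ and all runs of $\Phi$ use independent coins. Then
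\[
\E_\circ\Delta^2=\E_\circ\{D\,\Phi(V_2)\}-\E_\circ\{D\,\Phi(V_1)\}.
\]
The bounded variable $D$ can be generated from the encodings that Lemma~\ref{lem:hidden} provides for the new basis with $(a,b)=(0,2)$. Hence each expectation on the right changes by $\negl$ if a uniform multiple of $\bu_2-\bu_1$ is added to the exponent of $V_2$ or $V_1$, respectively. After this change, both exponents are uniform on $\mathrm{span}(\bu_0,\bu_1,\bu_2)$ and the two expectations coincide. It follows that $\E_\circ\Delta^2\le\negl$, and so $\E_\circ|\Delta|\le\negl$.

\medskip\noindent\textbf{Step 5. Completion of the proof.}
Couple the experiments of Steps~3 and~4 so that their datasets differ at most in record $J$. Given the basis and the two datasets, $\max(\Delta,0)$ is a fixed $[0,1]$-valued function of the output of the algorithm. Privacy therefore implies
\[
\E_*\Delta\le e^\varepsilon\,\E_\circ|\Delta|+\frac1{6n}\le\frac1{6n}+\negl .
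\]
As $n$ is a polynomial in $\lambda$, this contradicts \eqref{eq:trace} for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gmm}]
The constants in this proof depend only on $k$.

\medskip\noindent\textbf{Step 1. The non-private learner.}
Take the algorithm of \citet{bakshi2022}, and replace any singular component of its output by $\mathcal N(0,I_d)$. This cannot increase the distance to the absolutely continuous distribution $P_0$. With the conventions of Appendix~\ref{app:model}, the output always belongs to $\mathcal H=\mathcal G_{k,d}$, which satisfies Assumption~\ref{ass:explicit} with $K=1$.

Run this algorithm $O\{\log(2/\omega)\}$ times on fresh records. Estimate all pairwise distances between its outputs to within $\omega$ by Monte Carlo, using
\[
\TV(h,h')=\E_{x\sim h}\max\{1-h'(x)/h(x),0\}.
\]
Return the output with the smallest median estimated distance to all outputs. With probability at least $1-\omega$, all estimates are accurate and more than half of the outputs are within $C_k\omega^{c_k}$ of $P_0$. On this event, the selected output is within $3C_k\omega^{c_k}+2\omega$ of $P_0$. We thus obtain polynomial-time learners $L_\omega$ and constants $C_1>0$, $c_1\in(0,1]$ with the following property. Whenever the sampling distribution is within $\omega$ of $P_0$, the expected distance from the output of $L_\omega$ to $P_0$ is at most $C_1\omega^{c_1}$.

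\medskip\noindent\textbf{Step 2. The private learner.}
Replace $\delta$ by $\min(\delta,\omega)$ and let $\omega':=\omega^{c_1/2}$. Run Algorithm~\ref{alg} with the learner $L_\omega$ and with $N$ equal to the sample size of $L_{\omega'}$. Then apply $L_{\omega'}$ to its output. Proposition~\ref{prop:dp} and \eqref{eq:par} give the stated privacy, sample size and running time.

Theorem~\ref{thm:sample} applies with $\eta=(C_1+1)\omega^{c_1}$, so $\E\,\TV(Q,P_0)\le C_2\omega^{c_1}$ for some constant $C_2$. By Markov's inequality, $\TV(Q,P_0)\le\omega'$ outside an event of probability at most $C_2\omega'$. Whenever this bound holds, the guarantee of $L_{\omega'}$ applies to $Y_1,\ldots,Y_N$ conditionally on the block estimates. Consequently,
\[
\E\,\TV(\widehat h,P_0)\le C_1(\omega')^{c_1}+C_2\omega'+520\eta+\delta\le C\omega^{c},
\qquad c:=c_1^2/2,
\]
for some $C>1$. Taking $\omega=(\alpha/C)^{1/c}$ proves the final assertion.
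\end{proof}

\end{document}
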